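# Rigidity and automorphisms of affine complete intersections via loop spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the degree function on an affine weighted complete intersection that is quasi-smooth at infinity and has positive index is intrinsic up to scale, provided that one equation has degree more than twice every weight. A borderline case is also covered. We deduce the rigidity conjecture for Pham–Brieskorn hypersurfaces in all dimensions. We also show that no smooth hypersurface of degree and dimension at least three contains a cylinder, so there are smooth rational Fano varieties without cylinders. Finally, every automorphism of the complement of a smooth projective hypersurface of degree at least three is linear.

## 1. Introduction

We work over $\mathbb C$. An affine variety is *rigid* if it has no non-trivial $\mathbb G_a$-action. A *cylinder* is an open subset isomorphic to $S\times\mathbb A^1$ with $S$ affine.

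### Previous results

**Rigidity.** A conjecture going back to Kaliman–Zaidenberg [KZ] and Flenner–Zaidenberg [FZ] says that the hypersurface $x_1^{a_1}+\dots+x_n^{a_n}=0$, $n\ge3$, is rigid if all $a_i\ge 2$ and at most one $a_i$ equals $2$. It is known for $n=3$ [KZ]. Chitayat and Dubouloz [CDu] proved it for $n=4$, building on the theorem of Cheltsov, Park and Won on cubic surfaces [CPW]. For $n\ge5$ only partial results were known; see [CDa], [CDu] and the recent survey [Ch].

Kim, Kim and Won [KKW] determined the rigid cones over quasi-smooth del Pezzo complete intersections of index one. For del Pezzo hypersurfaces of arbitrary index, Dubouloz, Kim, Kishimoto and Won conjectured that an anticanonical polar cylinder exists exactly when the degree is a sum of two weights [DKKW, Conjecture 3.8].

**Cylinders.** For smooth Fano hypersurfaces of dimension at least three, the known obstructions to cylinders come from irrationality, non-ruledness or the $\alpha$-invariant [CPPZ]. By [KKPY] they now cover very general cubic fourfolds, but they do not apply to rational cubics. It is asked in [CDP] and [CPPZ, Questions 1.3 and 1.4] whether every smooth rational projective (or Fano) variety contains a cylinder.

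**Automorphisms.** Automorphisms of the complement of a smooth non-ruled hypersurface in projective space are linear. The case of a smooth cubic surface, a question attributed to Gizatullin, is described as wide open in [BPS]. The analogous statement for affine cubic threefolds is [CDP, Conjecture 1.1].

### New results

Give $x_1,\dots,x_n$ positive integer weights $w_i$. Let $f_1,\dots,f_c\in\mathbb C[x]$, with $1\le c\le n-2$, have weighted degrees $d_a>0$ and top-degree parts $F_a$. Put
$$U=\{f_1=\dots=f_c=0\},\qquad Y=\{F_1=\dots=F_c=0\}.$$
Call $U$, with these data, *admissible* if $dF_1,\dots,dF_c$ are linearly independent at every point of $Y\setminus\{0\}$. The case $U=Y$ is allowed.

For $0\ne g\in\mathcal O(U)$, let $\deg g$ be the least weighted degree of a polynomial representing $g$. If $U$ is admissible, then $Y$ is a connected normal complete intersection, and the associated graded ring of $\mathcal O(U)$ is the domain $\mathcal O(Y)$. Hence $U$ is integral, $\deg$ is additive, and $\mathcal O(U)^*=\mathbb C^*$.

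Put
$$I=\sum w_i-\sum d_a,\qquad d=\max d_a,\qquad w=\max w_i.$$
We call $I$ the *index*. Let $V_{\rm top}\subset\mathbb C^n$ be the span of the coordinate axes of weight $w$. Our hypothesis is
$$d>2w,\qquad\text{or}\qquad d=2w\ \text{ and }\ Y\cap V_{\rm top}=\{0\}.\tag{$*$}$$
When all weights are $1$, it says that $d\ge3$.

**Theorem 1.** *Let $U,U'$ be admissible, with indices $I,I'>0$ and degree functions $\deg,\deg'$. Suppose that $U$ satisfies $(*)$. Then every isomorphism $\sigma:U\to U'$ satisfies*
$$\frac{\deg\sigma^*g}{I}\le\frac{\deg' g}{I'}\qquad(0\neq g\in\mathcal O(U')).$$
*If $U'$ also satisfies $(*)$, equality holds.*

**Theorem 2.** *Every admissible $U$ satisfying $(*)$ is rigid.*

**Corollary 3.** *Let $F$ be weighted homogeneous of degree $d$ in $n\ge3$ variables, with an isolated critical point at the origin. The following are equivalent:*

1. *$\{F=0\}$ is not rigid;*
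2. *the Hessian of $F$ at $0$ has rank at least $2$;*
3. *$d=w_i+w_j$ for some $i\ne j$.*

*In particular, the Pham–Brieskorn rigidity conjecture holds in every dimension.*

**Corollary 4.**

1. *A smooth complete intersection in projective space, of dimension at least $3$ and with an equation of degree at least $3$, contains no cylinder.*
2. *A quasi-smooth well-formed Fano hypersurface of degree $d$ in $\mathbb P(w_1,\dots,w_n)$, $n\geq4$, which is not a linear cone, contains an anticanonical polar cylinder if and only if $d=w_i+w_j$ for some $i\ne j$.*

The Fermat cubic fourfold contains two disjoint planes and is therefore rational. So part 1 answers the questions of [CDP] and [CPPZ] negatively. Part 2 proves the conjecture of [DKKW], with linear cones excluded as usual, and extends it to all dimensions.

**Corollary 5.**

1. *Let $X,X'\subset\mathbb P^n$ be complete intersections of dimension at least $2$ and of the same multidegree, with some degree at least $3$. Let $D,D'$ be smooth hyperplane sections. Every isomorphism $X\setminus D\to X'\setminus D'$ extends to an isomorphism $X\to X'$.*
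2. *Let $D,D'\subset\mathbb P^{n-1}$, $n\ge3$, be smooth hypersurfaces with $\deg D\ge3$. Every isomorphism $\mathbb P^{n-1}\setminus D\to\mathbb P^{n-1}\setminus D'$ is linear.*

This proves [CDP, Conjecture 1.1] and answers Gizatullin's question.

### Method

The key idea of [KKW], following [CPW], is to single out the divisor at infinity of a cylinder and to compare orders of vanishing along it with its log discrepancy. Intersection estimates on the surface then give a contradiction.

Our result can be read as a similar comparison. The divisor at infinity of $U$ has log discrepancy $-I$ with respect to the residue volume form, so Theorem 1 compares ratios of pole order to log discrepancy. To prove it, we replace the divisor by the family of formal loops with a pole along it. Log discrepancy then becomes dimension, as in [ELM], and the intersection theory takes place on the loop space.

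Formal loop spaces are studied in [KV]. The use of loop rotation, and the products of Euler classes in §5, come from Givental [Gi]. The main new step is to evaluate these products in a formal group law of large height in characteristic $2$, where all denominators cancel. Morava $K$-theory is used to control finite stabilizers, in a different setting, in [AMS].

## 2. Intersection theory

Write $\mathrm{Ch}=CH_*/2$. For a section $s$ of a vector bundle on $X$, let $s^!$ be the refined Gysin map from $X$ to the zero scheme of $s$ [Fu, Chapters 6 and 14]. These maps commute with each other, with projective push-forward and with smooth pull-back. For a direct sum, $(s_1,s_2)^!=s_1^!s_2^!$. Pushing $s^!\alpha$ forward to $X$ gives the top Chern class applied to $\alpha$.

Algebraic cobordism $\Omega_*$ of quasi-projective schemes has the same operations, with the same properties and the self-intersection formula [LM, §6.6]. It is a module over the Lazard ring $\mathbb L$. We use three further facts [LM, Theorems 3.2.7, 3.6.3 and 4.5.1]:

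- For $X'\subset X$ closed, $\Omega_*(X')\to\Omega_*(X)\to\Omega_*(X\setminus X')\to0$ is exact.
- Pull-back to a torsor under a vector bundle is an isomorphism.
- $\Omega_*\otimes_{\mathbb L}\mathbb Z=CH_*$.

Let $H\ge2$ be a power of $2$. Over $\mathbb F_2[v]$, with $\deg v=H-1$, there is a graded formal group law whose $2$-series is $vz^H$. It is the law of connective Morava $K$-theory [Ra, Appendix A2]. Write $[j]\in\mathbb F_2[v][[z]]$ for its $j$-series.

If $j$ is odd, then $[jq]$ is a unit times $[q]$. Also $[2q]=v[q]^H$. So $[j]\ne0$ for all $j\geq1$, and if $q$ is a power of $2$, each $[j]$ with $1\le j<q$ divides $[q/2]$. This gives:

> **(D)** If $q$ is a power of $2$, any product of at most $H$ factors $[j]$ with $1\le j<q$ divides $[q]$.

Let $T=\mathbb G_m$ and fix $\nu\geq1$. For an affine $T$-scheme $X$ of finite type, or an invariant open subset of one, put
$$A(X)=\Omega_*\big((X\times(\mathbb A^{\nu+1}\setminus0))/T\big)\otimes_{\mathbb L}\mathbb F_2[v].$$
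This is a module over $R=A(\mathrm{pt})=\mathbb F_2[v][z]/(z^{\nu+1})$, and the character of weight $j$ has first Chern class $[j]$. The operations above, localization and homotopy invariance carry over to $A$.

Killing $v$ gives the group $\mathrm{Ch}$ of the mixed quotient. Killing $z$ as well gives $\mathrm{Ch}(X\times(\mathbb A^{\nu+1}\setminus0))=\mathrm{Ch}(X)$. Thus
$$A(X)/(v,z)A(X)=\mathrm{Ch}(X),\tag{1}$$
compatibly with push-forwards and Gysin maps.

If $X$ is closed and invariant in a representation $W$ of $T$, and $\alpha\in A(X)$, we write $|\alpha|_W\in A(W)=R$ for the push-forward of $\alpha$.

## 3. An invariant of affine varieties

In this section a *presentation* is a tuple $f=(f_1,\dots,f_c)$ in $\mathbb C[x_1,\dots,x_n]$ such that $U=\operatorname{Spec}\mathbb C[x]/(f)$ is integral of dimension $n-c$ and $\mathcal O(U)^*=\mathbb C^*$. No weights are needed.

For $\mathbf e\in\mathbb N^n$, consider the universal loop
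$$\gamma=(\gamma_1,\dots,\gamma_n),\qquad \gamma_i=\sum_{k\le e_i}x_{i,k}t^k .$$
For a polynomial $g$, write $g(\gamma)=\sum_j g_jt^j$. Each $g_j$ is a polynomial in finitely many $x_{i,k}$, and $g_j=0$ for large $j$.

For $\mathbf m\in\mathbb N^c$, define the scheme of approximate loops
$$\mathcal Z_f(\mathbf e,\mathbf m)=\{f_{a,j}=0\text{ for all }a\text{ and all }j\ge-m_a\}\subset\operatorname{Spec}\mathbb C[x_{i,k}].$$
For large $N_i$, the equations involve only the coordinates with $-N_i\le k\le e_i$. They define a closed subscheme $Z$ of the affine space $P$ with these coordinates, and $\mathcal Z_f=Z\times\mathbb A^\infty$.

A cycle on $Z$ has *relative dimension* $k$ if its dimension is
$$k+\sum_i(N_i+1)-\sum_a(m_a+1).$$
Let $C_k(f;\mathbf e,\mathbf m)$ be the part of $\mathrm{Ch}(Z)$ of relative dimension $k$. By homotopy invariance it does not depend on the $N_i$, which we enlarge whenever necessary.

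Increasing $\mathbf e$ gives a push-forward along a closed embedding. Increasing $\mathbf m$ gives the Gysin map of the new equations. These maps commute and preserve $k$, so we can define
$$C_k(f)=\varinjlim_{\mathbf e,\mathbf m}C_k(f;\mathbf e,\mathbf m).$$

For $r\in\mathbb R$, say that *$g\le r$ on a class* in $C_k(f)$ if the class is represented by a cycle on which $g_j$ vanishes for all $j>r$. This support condition is preserved by the transition maps. Put
$$\rho_k(g)=\inf\{r:\ g\le r\text{ on every class in }C_k(f)\}\in[-\infty,\infty].$$

**Proposition 6.** *The number $\rho_k(g)$ depends only on $k$, the variety $U$ and the function $g|_U$.*

*Proof.* Let $h\in(f)$. For fixed $\mathbf e$ and $r$ and all large $\mathbf m$, the $h_j$ with $j>r$ vanish on $\mathcal Z_f(\mathbf e,\mathbf m)$. So the condition $g\le r$ depends only on $g|_U$. We now show that two operations on presentations preserve $C_k$ together with these conditions.

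*Step 1: adding a variable $x_{n+1}$ and an equation $x_{n+1}-h(x_1,\dots,x_n)$.* The indices with $e_{n+1}\ge\deg_t h(\gamma)$ are cofinal. For these, the new equations determine $x_{n+1,j}$ for $j\ge-m_{c+1}$ and leave the remaining new coordinates free. So the new scheme is $Z\times\mathbb A^{N_{n+1}-m_{c+1}}$. Pull-back from $Z$ is an isomorphism on $\mathrm{Ch}$, also for closed subsets of $Z$, and it preserves relative dimension.

This isomorphism commutes with the old transition maps. Increasing $e_{n+1}$ changes nothing. Increasing $m_{c+1}$ restricts to a section of an $\mathbb A^1$-factor, which is compatible with pull-back. So we obtain an isomorphism of limits that respects the conditions $g\le r$.

*Step 2: replacing $f$ by another $c$-tuple $\tilde f$ generating the same ideal $J$.* Write $\tilde f=Mf$ with a polynomial matrix $M$. Both tuples are bases of $J/J^2$. Hence $\det M$ is a unit on $U$, and so it is congruent modulo $J$ to some $\lambda\in\mathbb C^*$.

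Fix $\mathbf e$. Let $B$ be the coordinate ring of $\mathcal Z_f(\mathbf e,\mathbf m^0)$, and put $O=B[[t^{-1}]]$ and $K=B((t^{-1}))$. Choose $\mathbf m^0$ so large that $\det M(\gamma)\in\lambda+t^{-1}O$. Then $M(\gamma)\in GL_c(K)$. Consider two families of lattices in $K^c$:
$$L_{\mathbf m}=\bigoplus_a t^{-m_a-1}O,\qquad \tilde L_{\mathbf m}=M(\gamma)^{-1}L_{\mathbf m}.$$
Every member of either family contains a member of the other. We use only lattices contained in $L_{\mathbf m^0}$.

For each lattice $L$, the $B$-module $K^c/L$ is free. So for $L'\subset L$, the finitely generated $B$-module $L/L'$ is projective. Since $\det M(\gamma)\in O^*$, the modules $L_{\mathbf m^0}/L_{\mathbf m}$ and $L_{\mathbf m^0}/\tilde L_{\mathbf m}$ have the same rank, as one checks over residue fields.

Let $\mathcal Z(L)\subset\operatorname{Spec}B$ be the zero scheme of the section $f(\gamma)$ of $L_{\mathbf m^0}/L$. For $L'\subset L$, the element $f(\gamma)$ gives a section of $L/L'$ over $\mathcal Z(L)$, with zero scheme $\mathcal Z(L')$. Any finite collection of these data is defined on a finite truncation. We therefore get Gysin maps
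$$\mathrm{Ch}(\mathcal Z(L))\to\mathrm{Ch}(\mathcal Z(L')).$$
They compose correctly because exact sequences of projective modules split.

The cofinal subsystem of the $L_{\mathbf m}$ is the system defined by $f$. For large $\mathbf m$ we have $\mathcal Z_{\tilde f}(\mathbf e,\mathbf m)\subset\operatorname{Spec}B$, and $M(\gamma)$ identifies the cofinal subsystem of the $\tilde L_{\mathbf m}$ with the system defined by $\tilde f$. So the two limits over $\mathbf m$ agree.

The identification preserves relative dimension by the equality of ranks. It preserves supports and commutes with increasing $\mathbf e$, because Gysin maps commute with closed push-forward.

*Step 3.* Let $f(x)$ and $f'(y)$ be two presentations of $U$. Write $y=h(x)$ and $x=h'(y)$ on $U$. The tuples $(f,\,y-h(x))$ and $(f',\,x-h'(y))$ have the same length, and both generate the kernel of $\mathbb C[x,y]\to\mathcal O(U)$. Steps 1 and 2 finish the proof. ∎

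## 4. Stratification by pole order

From now on $U$ is admissible. We use the cofinal indices
$$e_i=ew_i,\qquad m_a=md_a,\qquad N_i=Nw_i,$$
with integers $e,m\ge0$ and $N\ge(e+m)d$. Write $Z=Z_U(e,m,N)\subset P$. The torus $T$ acts on $P$ by rescaling $t$. The coordinate $x_{i,k}$ has weight $k$, and $f_{a,j}$ has weight $j$.

For real $l\in[0,e]$, put
$$P_l=\{x_{i,k}=0\text{ for }k>lw_i\},\qquad Z_l=Z\cap P_l.$$
Call $l\in(0,e]$ a *level* if some $lw_i$ is an integer. For a level $l$, let $V_l\subset\mathbb C^n$ be spanned by the axes with $lw_i\in\mathbb Z$, and put $Y_l=Y\cap V_l$. The leading coefficients $p=(x_{i,lw_i})\in V_l$ give a decomposition
$$P_l=V_l\times P_{l'},$$
where $l'$ is the preceding level, or $0$ if there is none. Here $T$ acts on $V_l$ with weights $lw_i$.

On $P_l$, the series $f_a(\gamma)$ has degree at most $ld_a$. If $ld_a\in\mathbb Z$, its coefficient in that degree is $F_a(p)$. Otherwise $F_a$ vanishes identically on $V_l$. Hence $Z_l$ is the zero scheme in $Y_l\times P_{l'}$ of
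$$s_l=(f_{a,j})_{-md_a\le j<ld_a}.$$
For a class $\beta$ on $Y_l$, put $\Theta_l(\beta)=s_l^!\,\mathrm{pr}^*\beta$. This is a class on $Z_l$, and we use the same notation for its image in $Z$.

**Lemma 7.** *Each of the groups $\mathrm{Ch}(Z)$ and $A(Z)$ is generated by the classes coming from $Z_0$ and the classes $\Theta_l(\beta)$.*

*Proof.* Fix a level $l$. Define the *depth* of $x_{i,k}$ to be $lw_i-k$, and that of $f_{a,j}$ to be $ld_a-j$. On $P_l$, an equation of depth $\delta>0$ has the form
$$f_{a,j}=\sum_{i:\ lw_i-\delta\in\mathbb Z}\frac{\partial F_a}{\partial x_i}(p)\,x_{i,lw_i-\delta}+(\text{a polynomial in coordinates of depth}<\delta).\tag{2}$$
For equations in $s_l$, all the coordinates in the sum are present in $P$, because $\delta\le(e+m)d\le N$.

The derivative $\partial F_a/\partial x_i$ vanishes on $V_l$ unless $l(d_a-w_i)\in\mathbb Z$. Since $ld_a-\delta=j$ is an integer, the sum in (2) contains every non-zero entry of $dF_a(p)$. By admissibility, for $p\in Y_l\setminus0$ the linear parts of the equations of depth $\delta$ are linearly independent.

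Solve the equations in order of increasing depth. This shows that
$$Z_l\setminus Z_{l'}\longrightarrow Y_l\setminus0$$
is an equivariant tower of torsors under vector bundles, and that $s_l$ is a submersion on each fibre $\{p\}\times P_{l'}$ with $p\ne0$. So the restriction of $\Theta_l(\beta)$ to $Z_l\setminus Z_{l'}$ is the pull-back of $\beta|_{Y_l\setminus0}$.

By homotopy invariance and localization, every class on $Z_l\setminus Z_{l'}$ arises in this way. Thus every class on $Z_l$ is the sum of some $\Theta_l(\beta)$ and a class from $Z_{l'}$. Induction on the level completes the proof. ∎

**Lemma 8.** *If $I>0$ and $k\ge0$, then $\rho_k(g)\le\dfrac{k+n}{I}\deg g$ for $0\ne g\in\mathcal O(U)$.*

*Proof.* The relative dimension of $\Theta_l(\beta)$ is
$$\dim\beta+\sum_i\#\{j\in\mathbb Z:1\le j<lw_i\}-\sum_a\#\{j\in\mathbb Z:1\le j<ld_a\}\ \ge\ Il-n.$$
By Lemma 7, every class of relative dimension $k$ is a sum of classes supported on spaces $P_l$ with $l\le(k+n)/I$. On $P_l$, a representative of $g$ of least degree satisfies $\deg_tg(\gamma)\le l\deg g$. ∎

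## 5. A class that cannot be moved off a constant loop

For an integer $l$ with $0\le l\le e$, let $\zeta_l\in\mathrm{Ch}(Z)$ be obtained from $[P_l]$ by the Gysin map of the equations
$$f_{a,j},\qquad -md_a\le j\le ld_a .$$
It has relative dimension $Il$. These classes are compatible with the transition maps, so they define $\zeta_l\in C_{Il}(f)$.

**Proposition 9.** *Suppose that $U=Y$ and that $(*)$ holds. Let $y\in Y\setminus0$, regarded as a constant loop. Let $W\subset Z$ be a closed $T$-invariant subset with $y\notin W$. Then $\zeta_0$ is not in the image of $\mathrm{Ch}(W)\to\mathrm{Ch}(Z)$.*

*Proof.* Choose $H\ge e\sum w_i$ in §2. The Euler class of $P/P_0$ is
$$E=\prod_{i=1}^n\prod_{k=1}^{ew_i}[k].$$
It is a non-zero power series. Choose $\nu$ so large that $E\ne0$ in $R$.

*Step 1: a functional.* Put $s_-=(F_{a,j})_{-md_a\le j\le0}$, and let $Q\subset P$ be its zero scheme. Then $Z\subset Q$ and $Z_0=Q\cap P_0$. At the $T$-fixed point $y$ we have
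$$dF_{a,j}=\sum_i\frac{\partial F_a}{\partial x_i}(y)\,dx_{i,j}.$$
So the differential of $s_-$ at $y$ is surjective, even on the subspace $P_0$.

Let $Q^\circ\subset Q$ be the invariant open set where this surjectivity on $P_0$ holds. Both $Q^\circ$ and $Z_0\cap Q^\circ$ are smooth, and the normal space of $Z_0$ in $Q$ at $y$ is $P/P_0$. Push-forward, restriction and pull-back to $y$ define an $R$-linear map
$$\varphi:A(Z)\to A(Q)\to A(Q^\circ)\to A(\{y\})=R.$$
It has the following properties.

(a) It vanishes on classes from $W$, since $y\notin W$.

(b) It sends classes from $Z_0$ into $ER$, by the self-intersection formula.

(c) If $X\subset P$ is closed and invariant, $X\cap Q\subset Z$ and $\alpha\in A(X)$, then $\varphi(s_-^!\alpha)=|\alpha|_P$. Indeed, the image of $s_-^!\alpha$ in $A(Q)$ is $|\alpha|_P\cdot s_-^![P]$, and $s_-^![P]$ restricts to $[Q^\circ]$.

In particular, the lift $\tilde\zeta_0=s_-^![P_0]\in A(Z)$ of $\zeta_0$ satisfies $\varphi(\tilde\zeta_0)=E$.

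*Step 2: the image of $\varphi$ lies in $ER$.* By Lemma 7 and (b), it suffices to consider $\Theta_l(\beta)$ with $\beta\in A(Y_l)$. Put $b=|\beta|_{V_l}$, and write $E=E_lD_l$, where
$$D_l=\prod_i\prod_{1\le k\le lw_i}[k]$$
and $E_l$ is the Euler class of $P/P_l$. The section $s_l$ consists of $s_-$ and the equations $F_{a,j}$ with $1\le j<ld_a$. By (c),
$$\varphi(\Theta_l(\beta))=E_l\cdot b\cdot\prod_a\prod_{1\le j<ld_a}[j].$$
It is therefore enough to show that
$$D_l\ \text{ divides }\ b\prod_{1\le j<ld}[j].\tag{3}$$
The product $D_l$ has at most $H$ factors. Since $l$ is a level, $lw\ge1$. Let $q\geq 2$ be the power of $2$ with $lw<q\le2lw$.

If $q<ld$, then $[q]$ occurs on the right of (3), and $D_l$ divides $[q]$ by (D).

Otherwise $ld\le q\le2lw$. By $(*)$, we then have $d=2w$ and $Y\cap V_{\rm top}=\{0\}$, and $q'=lw=q/2$ is a power of $2$. Put $r=\dim V_{\rm top}$. Then $D_l=[q']^rD'$, where $D'$ is a product of factors $[k]$ with $k<q'$. By (D), $D'$ divides $[q']$, which occurs in the product in (3) because $q'<ld$.

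It remains to show that $[q']^r$ divides $b$. Gysin restriction from $V_l$ to its subrepresentation $V_{\rm top}$ is the identity of $R$. It sends the push-forward of $\beta$ to a class coming from $Y_l\cap V_{\rm top}=\{0\}$. So $b$ is a multiple of the Euler class $[q']^r$ of $V_{\rm top}$. This proves (3).

*Step 3.* Suppose that $\zeta_0$ comes from $\mathrm{Ch}(W)$. By (1),
$$\tilde\zeta_0=\alpha+v\beta_1+z\beta_2,$$
where $\alpha$ comes from $A(W)$ and $\beta_1,\beta_2\in A(Z)$. Applying $\varphi$ gives $E=\varepsilon E$ for some $\varepsilon\in(v,z)$.

The $z^0$-coefficient of $1-\varepsilon$ is a non-zero element of the domain $\mathbb F_2[v]$. So $1-\varepsilon$ is not a zero divisor in $R$. Hence $E=0$, a contradiction. ∎

**Lemma 10.** *If $U$ satisfies $(*)$, then $\rho_{Il}(g)\ge l\deg g$ for all integers $l\ge0$ and all $0\ne g\in\mathcal O(U)$.*

*Proof.* Represent $g$ by a polynomial of least weighted degree $\mu$, with top-degree part $G$. By minimality, $G\notin(F_1,\dots,F_c)$. So $G(y)\ne0$ for some $y\in Y\setminus0$.

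Suppose that $\rho_{Il}(g)<l\mu$. Then for suitable $e\ge l$, $m$ and $N$, the class $\zeta_l\in\mathrm{Ch}(Z_U(e,m,N))$ is represented by a cycle in $\{g_{l\mu}=0\}$.

We degenerate $U$ to $Y$. For a polynomial $h$ of weighted degree $\kappa$, put
$$h^u=u^\kappa h(u^{-w_1}x_1,\dots,u^{-w_n}x_n)\in\mathbb C[x,u].$$
The equations $f^u_{a,j}=0$, $j\ge-md_a$, define a closed subscheme of $P\times\mathbb A^1_u$. Over $u\ne0$, rescaling identifies it with $Z_U\times\mathbb G_m$. Its fibre over $0$ is $Z_Y$.

Define $\mathrm{sp}:\mathrm{Ch}(Z_U)\to\mathrm{Ch}(Z_Y)$ by pulling back to $Z_U\times\mathbb G_m$, extending over $u=0$, and applying $u^!$. This does not depend on the extension, because $u^!$ kills classes supported on $u=0$.

Since Gysin maps commute, $\mathrm{sp}(\zeta_l)=\zeta_l$. Taking closures shows that $\mathrm{sp}$ sends cycles in $\{g_{l\mu}=0\}$ to cycles in $\{G_{l\mu}=0\}$. So $\zeta_l\in\mathrm{Ch}(Z_Y(e,m,N))$ is supported on $\{G_{l\mu}=0\}$.

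As the $F_a$ and $G$ are homogeneous, the substitution $\gamma_i\mapsto t^{-lw_i}\gamma_i$ is an isomorphism
$$Z_Y(e,m,N)\cong Z_Y(e-l,\,m+l,\,N+l)$$
that takes $\zeta_l$ to $\zeta_0$ and $\{G_{l\mu}=0\}$ to $\{G_0=0\}$. The last set is $T$-invariant and does not contain the constant loop $y$. This contradicts Proposition 9. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** By Lemma 10, Proposition 6 and Lemma 8, for every $l\ge1$,
$$l\deg\sigma^*g\ \le\ \rho_{Il}(\sigma^*g)=\rho_{Il}(g)\ \le\ \frac{Il+n'}{I'}\deg'g,$$
where $n'$ is the number of variables for $U'$. Divide by $Il$ and let $l\to\infty$. If $U'$ satisfies $(*)$, apply the same argument to $\sigma^{-1}$. ∎

**Proof of Theorem 2.** Let $\partial\ne0$ be a locally nilpotent derivation of $\mathcal O(U)$. We first show that $I>0$.

By the local slice construction, $U$ contains an open set $S\times\mathbb A^1_t$. We may take $S$ smooth and affine, with étale coordinates $b_1,\dots,b_{n-c-1}$. Write $db=db_1\wedge\dots\wedge db_{n-c-1}$. The residue form on the smooth locus of $U$ is
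$$\omega=\pm\frac{\bigwedge_{i\notin J}dx_i}{\Delta_J},\qquad \Delta_J=\det(\partial f_a/\partial x_i)_{i\in J},\quad |J|=c.$$
It vanishes nowhere. So on $S\times\mathbb A^1$ it is a unit of $\mathcal O(S)$ times $db\wedge dt$.

Put $l=\max_i(\deg_tx_i)/w_i>0$. The coefficients of $t^{lw_i}$ in the $x_i$ form a non-zero $\mathbb C(S)$-point $p$ of $Y$. Choose $J$ such that the corresponding Jacobian minor of $F$ is non-zero at $p$. Then
$$\deg_t\Delta_J=l\Big(\sum_a d_a-\sum_{i\in J}w_i\Big).$$
The coefficient of $db\wedge dt$ in $\bigwedge_{i\notin J}dx_i$ has $t$-degree at most $l\sum_{i\notin J}w_i-1$. These two degrees are equal, so $lI\ge1$.

By Theorem 1, every automorphism of $U$ therefore preserves $\deg$. Since $\dim U\ge2$, there is a non-constant $h\in\ker\partial$. Choose $g$ with $\partial g\ne0=\partial^2g$. The automorphism $\exp(h^k\partial)$ sends $g$ to $g+h^k\partial g$, whose degree tends to infinity with $k$. This is a contradiction. ∎

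**Proof of Corollary 3.** The polynomial $F$ has no linear term, and $Y=\{F=0\}$ is admissible. Let $V_+$ be the span of the axes of weight at least $d/2$. An axis of weight greater than $d/2$ lies in $Y$. On the span of the axes of weight $d/2$, the polynomial $F$ is a quadratic form.

Suppose that $Y\cap V_+=\{0\}$. Then no weight exceeds $d/2$, and at most one weight equals $d/2$. So conditions 2 and 3 fail. Also $(*)$ holds, so condition 1 fails by Theorem 2.

Otherwise, after a graded linear change of coordinates, the $x_1$-axis lies in $Y$ and $w_1\ge d/2$. Then $F=x_1h+B$ with $h,B\in\mathbb C[x_2,\dots,x_n]$. As $dF\neq0$ at $(1,0,\dots,0)$, the homogeneous polynomial $h$ has a linear term, say $x_2$. Taking $h$ as a new coordinate in place of $x_2$, we obtain
$$F=x_1x_2+B(x_2,\dots,x_n)\tag{4}$$
for a new polynomial $B$. So conditions 2 and 3 hold. The derivation $x_2\partial_{x_3}-(\partial B/\partial x_3)\partial_{x_1}$ is locally nilpotent, kills $F$, and is non-zero on $Y$. So condition 1 holds. ∎

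**Proof of Corollary 4.** Write the variety as $X=\operatorname{Proj}\mathcal O(Y)$. We use the lifting argument of [KPZ].

Suppose that $D_+(h)\cong S\times\mathbb A^1$ with $S$ smooth, and that $\mathbb G_m$ acts freely on $Y_h=\{h\ne0\}\subset Y$. Since $\operatorname{Pic}(S\times\mathbb A^1)=\operatorname{Pic}S$, the torsor $Y_h\to D_+(h)$ is pulled back from $S$. So $Y_h$ is a cylinder and carries a non-zero locally nilpotent derivation $\partial$. This derivation kills the unit $h$. For large $k$, the derivation $h^k\partial$ preserves $\mathcal O(Y)$, so $Y$ is not rigid.

(1) By the Lefschetz theorem and projective normality, the complement of a cylinder is the zero set of a homogeneous polynomial $h$. The argument above then contradicts Theorem 2.

(2) Since $-K_X=\mathcal O_X(I)$, an anticanonical polar cylinder is the same as a cylinder of the form $D_+(h)$. Inverting a function on $S$, we may assume that it is smooth. For quasi-smooth well-formed $X$, we have $\operatorname{Sing}X=X\cap\operatorname{Sing}\mathbb P(w_1,\dots,w_n)$ [Di, Proposition 8]. So $\mathbb G_m$ acts freely on $Y_h$. Thus $Y$ is not rigid, and Corollary 3 gives $d=w_i+w_j$.

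Conversely, if $d=w_i+w_j$, we may assume (4). Eliminating $x_1$ identifies $D_+(x_2x_4\cdots x_n)\subset X$ with an affine toric variety whose cone is a single ray. This variety is $\mathbb A^1\times\mathbb G_m^{n-3}$. ∎

**Proof of Corollary 5.** (1) The varieties $U=X\setminus D$ and $U'=X'\setminus D'$ are admissible with all weights $1$. They satisfy $(*)$ and have the same index $I$. We claim that an isomorphism $\sigma:U\to U'$ preserves degrees. For $I>0$, this is Theorem 1.

For $I\le0$, the argument is classical. Since $K_D=\mathcal O_D(-I)$ has a section, $D$ is not ruled. The divisorial valuation $\operatorname{ord}_D\circ\,\sigma^*$ has its centre in $D'$, along which $X'$ is smooth. Exceptional divisors over smooth varieties are ruled by Abhyankar's theorem [Ko, VI.1.2]. So this valuation is $\operatorname{ord}_{D'}$. As $\deg=-\operatorname{ord}_D$, the claim follows.

Thus $\sigma^*$ identifies the spaces of functions of degree at most $1$. These spaces define the projective embeddings of $X$ and $X'$, so $\sigma$ extends.

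(2) The Picard groups of the complements show that $D=\{F=0\}$ and $D'=\{F'=0\}$ have the same degree $d$. By [BPS, Proposition 2.1 and Remark 2.2], an isomorphism of the complements is given by forms $\Phi_1,\dots,\Phi_n$ of a common degree that also define an isomorphism $\{F=1\}\to\{F'=1\}$.

By the proof of (1), each $\Phi_i$ agrees on $\{F=1\}$ with a non-constant affine-linear function. It is an eigenfunction for the scalar action of the $d$-th roots of unity, so this function has no constant term. Hence the isomorphism is linear. ∎
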